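\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[hmargin=3.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\inrad}{inrad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[The Cohn-Vossen inequality for convex domains]{The Cohn-Vossen inequality for convex domains holds exactly up to dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Cohn-Vossen, Poor and Walter, the total Gauss--Bonnet curvature of a compact convex domain of nonnegative sectional curvature is at most its Euler characteristic in dimensions $2$, $4$ and $6$. We show that this inequality is false in every even dimension $n\ge 8$. In fact $\RR^n$ carries a complete metric of positive sectional curvature in which it fails for every sufficiently large compact totally convex set. In the positive direction, we prove that the first intrinsic volume of a positively curved convex domain of dimension $7$ is at least twice its inradius, although the integrand has no sign. The constant is sharp.
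\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Cohn-Vossen inequality}
Let $\Pf$ denote the Gauss--Bonnet integrand of an even-dimensional Riemannian manifold, normalized so that it integrates to the Euler characteristic on closed manifolds. Cohn-Vossen \cite{CV} proved that a complete open surface $M$ of finite topology and integrable curvature satisfies
\begin{equation}\label{eq:limit}
\int_M \Pf\le \chi(M).
\end{equation}
Without a curvature assumption this is false in higher dimensions, even for hypersurfaces of $\RR^5$ with conical ends \cite{DK}. Finding the right generalization is a classical problem, cf.\ \cite{Yau}.

Nonnegative sectional curvature is the natural hypothesis. By Cheeger and Gromoll \cite{CG}, it provides an exhaustion of $M$ by compact totally convex sets $K$. Hence \eqref{eq:limit} follows, whenever the integral exists, from the inequality
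\begin{equation}\label{eq:convex}
\int_K \Pf\le \chi(K)\qquad\text{for compact convex } K.
\end{equation}
Along these lines Poor \cite{Poor} and Greene--Wu \cite{GW76} treated dimension four, and Walter \cite{Walter} reached dimension six. If the curvature operator is nonnegative, then \eqref{eq:convex} holds in all even dimensions, since every term of the Gauss--Bonnet formula is then nonnegative, cf.\ \cite{BK}. The signs of these terms also play a role in recent work on total scalar curvature \cite{GLL,Xu} and on convex hypersurfaces in Cartan--Hadamard manifolds \cite{Ghomi}.

Walter's argument stops at dimension six because it uses Milnor's theorem \cite{Chern55} that nonnegative sectional curvature implies $\Pf\geq0$ in dimension four. Geroch \cite{Geroch} showed that the analogous statement in dimension six is false, see also \cite{Klembeck}. His example is pointwise. It removes the proof of \eqref{eq:convex} in higher dimensions, but does not say whether the inequality is true, and we know of no earlier answer to this question.

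\subsection{Convex domains}
By a \emph{convex domain} we mean a compact connected Riemannian manifold with nonempty smooth boundary whose second fundamental form is positive semidefinite. Our first theorem determines the range of validity of \eqref{eq:convex}.

\begin{maintheorem}\label{thm:A}
Let $n$ be even. The inequality $\int_K\Pf\le\chi(K)$ holds for all $n$-dimensional convex domains $K$ of nonnegative sectional curvature if and only if $n\le 6$.
\end{maintheorem}

The new part is the failure for $n\ge 8$. One might hope to rescue the classical argument by choosing the exhaustion well. This is not possible. Recall that a set is \emph{totally convex} if it contains every geodesic segment whose endpoints it contains. Sublevel sets of convex functions are examples.

\begin{maintheorem}\label{thm:B}
Let $n\ge 8$ be even. There is a complete metric of positive sectional curvature on $\RR^n$ with the following properties.
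\begin{enumerate}
\item The closed metric balls $B_r$ about the origin are totally convex discs with smooth, strictly convex boundary, and for some $\beta>0$
\[
\int_{B_r}\Pf=1+\beta e^{-r}+O(e^{-2r}),\qquad r\to\infty .
\]
\item There is $r_0$ such that every compact totally convex set $K\supset B_{r_0}$ satisfies
\[
\int_K\Pf>1=\chi(K).
\]
\end{enumerate}
\end{maintheorem}

These theorems settle \eqref{eq:convex}, but they fall short of deciding \eqref{eq:limit}. In our examples the total curvature of $\RR^n$ equals $1$, and this value is approached from above.

\subsection{Odd dimensions}
In odd dimensions the role of the Euler characteristic is taken by the first intrinsic volume $\mu_1$. It is one of the coefficients in Weyl's tube formula \cite{Weyl}, and for convex bodies in Euclidean space it is a multiple of the mean width. By Geroch's example, its integrand has no sign in positive curvature from dimension seven on. Nevertheless, positivity of the integral survives in dimension seven. Write $\inrad(K)=\max_K\dist(\,\cdot\,,\partial K)$.

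\begin{maintheorem}\label{thm:C}
Let $K$ be a convex domain of positive sectional curvature and dimension $3$, $5$ or $7$. Then
\[
\mu_1(K)\ge 2\inrad(K),
\]
and the constant $2$ is optimal.
\end{maintheorem}

This bears on \eqref{eq:limit} in dimension eight. Suppose that $M^8$ is isometric, outside a compact set, to the end of the cone $dr^2+\epsilon^2r^2g_\Sigma$ over a closed manifold $\Sigma^7$. Then
\begin{equation}\label{eq:cone}
\chi(M)-\int_M\Pf=\frac{\epsilon}{2\pi}\,\mu_1(\Sigma)+O(\epsilon^3),
\end{equation}
where the error term depends only on $(\Sigma,g_\Sigma)$.

\begin{corollary}\label{cor}
Let $\Sigma^7$ be a closed manifold of positive sectional curvature which is separated by a closed totally geodesic hypersurface. Then $\mu_1(\Sigma)>0$. Consequently \eqref{eq:limit} holds strictly for sufficiently thin conical ends over $\Sigma$.
\end{corollary}

\subsection{Our approach}
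By Chern's formula, $\chi(K)-\int_K\Pf$ is the integral over $\partial K$ of a polynomial in the curvature tensor $R$ and the second fundamental form $A$. In dimension eight its only term without a sign is $R^3\wedge A$. This term is linear in $A$ and the others are at least cubic, so it dominates when the boundary is almost totally geodesic.

It is not enough to insert Geroch's tensor into a totally geodesic hypersurface and then move the hypersurface. To first order this makes $A$ a Hessian, and $\int R^3\wedge\Hess u=0$ by the second Bianchi identity. We vary the ambient metric instead. Proposition~\ref{prop:end} shows that on a positively curved, asymptotically cylindrical end one may prescribe independently the curvature tensor of the cross-section at one point and the leading term of $A$, the latter being an arbitrary positive semidefinite tensor field. We then concentrate $A$ where $R^3$ is negative.

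The proof of Theorem~\ref{thm:C} rests on the opposite phenomenon. Along the level sets of the distance to the boundary, the term without a sign has constant weight, and it can therefore be absorbed by the Gauss--Bonnet theorem in dimension six.

We work throughout with double forms, as in Gray's book \cite{Gray}, and use the description of the intrinsic volumes given in \cite{FW,BFSW}.

\section{Background on double forms and curvature integrals}

\subsection{Double forms}
A \emph{double form} of type $(p,q)$ on a Euclidean space $V$ is an element of $\bigwedge^pV^*\otimes\bigwedge^qV^*$. Double forms are multiplied factor by factor. Symmetric bilinear forms, such as the metric $g$, have type $(1,1)$. Algebraic curvature tensors have type $(2,2)$. Our sign convention is that $R(X,Y;X,Y)$ is the sectional curvature for orthonormal $X,Y$, so the unit sphere has $R=\frac12g^2$.

If $\eta$ has type $(p,p)$ and $E\subset V$ is a subspace with orthonormal basis $e_1,\dots,e_p$, we put
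\[
\eta(E)=\eta(e_1,\dots,e_p;e_1,\dots,e_p).
\]
Let $d=\dim V$, and let $A$ be a symmetric bilinear form with orthonormal eigenbasis $e_1,\dots,e_d$ and eigenvalues $a_1,\dots,a_d$. Writing $E_I=\operatorname{span}\{e_i: i\in I\}$, we have
\begin{equation}\label{eq:expand}
(\eta\wedge A^{d-p})(V)=(d-p)!\sum_{|I|=p}\eta(E_I)\prod_{i\notin I}a_i .
\end{equation}

We need two classical facts.

\begin{theorem}\label{thm:MG}
\begin{enumerate}
\item \textup{(Milnor, see \cite{Chern55})} If an algebraic curvature tensor $R$ on $\RR^4$ has nonnegative sectional curvature, then $R^2(\RR^4)\ge0$.
\item \textup{(Geroch \cite{Geroch})} There is an algebraic curvature tensor $R$ on $\RR^6$ with nonnegative sectional curvature and $R^3(\RR^6)<0$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:sign}
If $R$ has nonnegative sectional curvature, $A\ge 0$ and $l\le 2$, then $(R^l\wedge A^{d-2l})(V)\ge0$.
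\end{lemma}

\begin{proof}
Combine \eqref{eq:expand} with Theorem~\ref{thm:MG}(1).
\end{proof}

\begin{lemma}\label{lem:geroch}
Let $l\ge3$ and $d\ge 2l$. There are an algebraic curvature tensor $S$ on $\RR^d$ with sectional curvature at least $1$ and a subspace $E$ of dimension $2l$ such that $S^l(E)<0$.
\end{lemma}

\begin{proof}
Write $\RR^d=E\oplus E^\perp$ with $E=\RR^6\oplus(\RR^2)^{l-3}$. Let $S_0$ be the direct sum of Geroch's tensor $R$, of $l-3$ copies of the curvature tensor of the unit $2$-sphere, and of the zero tensor on $E^\perp$. Then $S_0$ has nonnegative sectional curvature, and $S_0^l(E)=\frac{l!}{3!}R^3(\RR^6)<0$. Take $S=\epsilon^{-1}S_0+\frac12 g^2$ with $\epsilon>0$ small.
\end{proof}

\subsection{The Euler characteristic and the first intrinsic volume}
For $0\le l\le m$ put
\[
b_l=b_{m,l}=\frac{1}{(2\pi)^m\, l!\,(2m-2l-1)!!},\qquad (-1)!!=1 .
\]
Let $K$ be a compact Riemannian manifold with boundary, let $\nu$ be the outer unit normal, and let $A(X,Y)=\langle\nabla_X\nu,Y\rangle$ on $T\partial K$. Integrals are taken with respect to the Riemannian measures, and $R$ denotes the curvature tensor of $K$, also along $\partial K$.

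If $\dim K=2m$, then $\Pf=b_mR^m(TK)$, and Chern's formula \cite{Chern45} reads
\begin{equation}\label{eq:chern}
\chi(K)=\int_K\Pf+\sum_{l=0}^{m-1}b_l\int_{\partial K}(R^l\wedge A^{2m-2l-1})(T\partial K).
\end{equation}
If $\dim K=2m+1$, then the first intrinsic volume is
\begin{equation}\label{eq:mu}
\mu_1(K)=b_m\int_K(R^m\wedge g)(TK)+\sum_{l=0}^{m-1}b_l\int_{\partial K}(R^l\wedge A^{2m-2l-1}\wedge g)(T\partial K).
\end{equation}
Both formulas appear in this notation in \cite[\S3.5]{BFSW}, following \cite{FW}. The next lemma is a special case of a computation made there. We include the short proof.

\begin{lemma}\label{lem:variation}
Let $\dim K=2m+1$. Let $f$ be a smooth function on $K$ that is constant on $\partial K$ and takes its minimum there. Suppose that $\min f\le s<t<\max f$ and that $f$ has no critical value in $[s,t]$. Put $\nu=-\nabla f/|\nabla f|$, and let $A$ be the second fundamental form of the level sets with respect to $\nu$. Then
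\[
\mu_1(\{f\ge s\})-\mu_1(\{f\ge t\})=\int_{\{s\le f\le t\}}Q,\qquad Q:=\sum_{l=0}^m b_l\,(R^l\wedge A^{2m-2l})(\nu^\perp).
\]
\end{lemma}

\begin{proof}
Let $D$ be the exterior covariant derivative in the first factor. Define double forms of types $(0,1)$, $(1,1)$, $(2,1)$ and $(2,2)$ by
\[
\theta=\langle\nu,\cdot\rangle,\quad \omega=D\theta,\quad R_0(X,Y;Z)=R(X,Y;Z,\nu),\quad \widehat R=R+\theta\wedge R_0 .
\]
Then $D\omega=R_0$ and $DR=Dg=0$, and $R^l=\widehat R^l-l\,\theta\wedge R_0\wedge R^{l-1}$. With $a=2m-2l-1$ it follows that
\[
D(\theta\wedge R^l\wedge\omega^{a})=\widehat R^l\wedge\omega^{a+1}+\theta\wedge R_0\wedge\big(a\,R^l\wedge\omega^{a-1}-l\,R^{l-1}\wedge\omega^{a+1}\big).
\]
Since $(2m-2l-1)b_l=(l+1)b_{l+1}$, the sum over $l$ telescopes:
\[
b_mR^m+D\sum_{l=0}^{m-1}b_l\,\theta\wedge R^l\wedge\omega^{2m-2l-1}=\sum_{l=0}^m b_l\,\widehat R^l\wedge\omega^{2m-2l}.
\]
Multiply by $g$ and evaluate on $TK$. Both $\widehat R$ and $\omega$ vanish when $\nu$ is inserted in the second factor, so the right-hand side becomes $Q$. Now apply Stokes' theorem and \eqref{eq:mu}.
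\end{proof}

\subsection{Metrics in normal form}
Consider a metric $dr^2+\gamma_r$ on $I\times\Sigma$. The slices have second fundamental form $A=\frac12\gamma_r'$. Let $A\circ A$ be the bilinear form of the squared shape operator. For $X,Y,Z$ tangent to a slice, the Gauss, Riccati and Codazzi equations are
\begin{align}
R|_{T\Sigma}&=R^{\gamma_r}-\tfrac12A^2,\label{eq:gauss}\\
R(X,\partial_r;X,\partial_r)&=-\tfrac12\gamma_r''(X,X)+(A\circ A)(X,X),\label{eq:riccati}\\
|R(X,Y;Z,\partial_r)|&=|(\nabla_XA)(Y,Z)-(\nabla_YA)(X,Z)|,\label{eq:codazzi}
\end{align}
where $\nabla$ is the Levi-Civita connection of $\gamma_r$.

Every $2$-plane has an orthonormal basis $X,\ \cos\vartheta\,Y+\sin\vartheta\,\partial_r$ with $X,Y$ orthonormal and tangent to the slice. Its curvature is a quadratic form in $(\cos\vartheta,\sin\vartheta)$, which gives the following criterion.

\begin{lemma}\label{lem:criterion}
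Suppose that at some point the planes tangent to the slice have curvature at least $\kappa_T>0$, the planes containing $\partial_r$ have curvature at least $\kappa_r>0$, and $4|\nabla A|^2<\kappa_T\kappa_r$. Then all sectional curvatures at this point are positive.
\end{lemma}

\section{Positively curved ends with prescribed asymptotics}

Let $g_0$ be the unit round metric on $S^d$, $d\ge2$. Fix $p\in S^d$ and an algebraic curvature tensor $S$ on $T_pS^d$ with sectional curvature at least $1$.

\subsection{Prescribing the curvature at a point}
The following lemma is an instance of Gromov's local flexibility principle \cite{Gromov,BH}. The logarithmic cutoff in its proof is standard.

\begin{lemma}\label{lem:implant}
For every $\delta>0$ there is a smooth symmetric $2$-tensor $q$ on $S^d$ with $\|q\|_{C^1}\le\delta$ such that
\begin{enumerate}
\item for all $s\in[0,1]$, the tensor $g_0+sq$ is a metric of sectional curvature at least $\frac12$;
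\item $q(p)=0$, and the curvature tensor of $g_0+q$ at $p$ is $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use normal coordinates $x$ at $p$, and let $S_1=\frac12g_0^2|_p$ be the round curvature tensor. Put
\[
P_{ij}(x)=-\tfrac13(S-S_1)(e_i,x;e_j,x).
\]
For small $\rho>0$ choose a smooth function $\zeta\colon[0,\infty)\to[0,1]$ which equals $1$ near $0$, vanishes on $[\rho,\infty)$, and satisfies $|t\zeta'(t)|+|t^2\zeta''(t)|\le\rho$. For instance, one can take a fixed cutoff function of $\epsilon\log(t/\rho)$ with $\epsilon$ small. Put $q=\zeta(|x|)P$.

On the ball $|x|\le\rho$ we have
\[
q=O(\rho^2),\qquad \partial q=O(\rho),\qquad \partial^2q=\zeta\,\partial^2P+O(\rho).
\]
There the metric $g_0+sq$ is Euclidean up to $O(\rho)$ in $C^1$. Its curvature tensor is therefore
\[
(1-s\zeta)S_1+s\zeta S+O(\rho),
\]
uniformly in $s$. A convex combination of $S_1$ and $S$ has sectional curvature at least $1$, so (1) holds for small $\rho$. Near $p$ we have $(g_0+q)_{ij}=\delta_{ij}-\frac13S(e_i,x;e_j,x)+O(|x|^3)$, which gives (2).
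\end{proof}

\subsection{Prescribing the second fundamental form at infinity}

\begin{proposition}\label{prop:end}
There is a metric $g_1$ on $S^d$, equal to $g_0$ at $p$ and with curvature tensor $S$ at $p$, which has the following property. For every smooth positive semidefinite symmetric $2$-tensor $k$ on $S^d$ there are $\eta>0$ and a smooth complete metric of positive sectional curvature on $\RR^{d+1}$, given in polar coordinates by $dr^2+\gamma_r$, such that $\gamma_r'$ is positive definite for all $r>0$ and
\begin{equation}\label{eq:end}
\gamma_r=\tanh^2(r)\,g_1-\eta e^{-r}k,\qquad r\ge3 .
\end{equation}
\end{proposition}

\begin{proof}
Put $w=\tanh r$, so that $w'=\sech^2r=1-w^2$ and $-w''/w=2w'$. Fix a smooth function $s\colon[0,\infty)\to[0,1]$ with $s=0$ on $[0,1]$ and $s=1$ on $[2,\infty)$. Fix also a smooth function $\tau$ with $\tau=0$ on $[0,2]$ and $\tau(r)=e^{-r}$ on $[3,\infty)$. With $q$ as in Lemma~\ref{lem:implant}, define
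\[
g_1=g_0+q,\qquad \gamma_r=w^2\big(g_0+s(r)q\big)-\eta\,\tau(r)k .
\]
We first choose $\delta$, independently of $k$, and then $\eta$. Note that $w'^2\le\frac14$ for $r\ge1$.

\emph{The region $r\le1$.} Here the metric is $dr^2+w^2g_0$. It is smooth at the origin because $w$ is odd and $w'(0)=1$. Its sectional curvatures lie between the positive quantities $2w'$ and $(1-w'^2)/w^2$.

\emph{The region $1\le r\le2$.} Here $A=\frac{w'}{w}\gamma_r+\frac12w^2s'q$. The tensors $A$, $\gamma_r''$ and $\nabla A$ involve at most one derivative of $q$. So, with constants independent of $\delta$, we have
\[
A=\tfrac{w'}w\gamma_r+O(\delta),\qquad -\tfrac12\gamma_r''+A\circ A=2w'\gamma_r+O(\delta),\qquad \nabla A=O(\delta).
\]
By \eqref{eq:gauss} and Lemma~\ref{lem:implant}(1), the planes tangent to the slices have curvature at least
\[
\frac{1/2-w'^2}{w^2}-O(\delta)\ge\frac14-O(\delta).
\]
For small $\delta$ we thus have $A>0$, and Lemma~\ref{lem:criterion} applies. We fix such a $\delta$. From now on constants may depend on $g_1$ and $k$, but not on $r$ or $\eta$.

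\emph{The region $2\le r\le3$.} For $\eta=0$ the metric is the warped product $dr^2+w^2g_1$. It has $A>0$, $\nabla A=0$, radial curvature $2w'$ and tangential curvature at least $\frac14$. By compactness, the curvature and $A$ remain positive for small $\eta$.

\emph{The region $r\ge3$.} For small $\eta$ we have $\frac12g_1\le\gamma_r\le g_1$, and $\gamma_r=w^2g_1+O(\eta)$ in $C^2(S^d)$. Moreover
\begin{equation}\label{eq:A}
A=ww'g_1+\tfrac12\eta e^{-r}k=\frac{w'}{w}\gamma_r+\eta e^{-r}\Big(\frac12+\frac{w'}{w}\Big)k .
\end{equation}
Hence $A>0$ and $|\nabla A|\le C\eta e^{-r}$. The tangential curvature is at least $\frac14-O(\eta)\ge\frac15$. Finally, $w^2\geq\frac23$ gives
\[
(w^2)''=2w'(1-3w^2)\le-2w'\le-2e^{-2r}.
\]
Since $k\ge0$, it follows that
\[
-\tfrac12\gamma_r''+A\circ A\ \ge\ e^{-2r}g_1+\tfrac12\eta e^{-r}k\ \ge\ e^{-2r}\gamma_r .
\]
By Lemma~\ref{lem:criterion} the curvature is positive as soon as $4C^2\eta^2e^{-2r}<\frac15e^{-2r}$. This condition does not depend on $r$, and it holds for small $\eta$.

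The metric is complete because $r$ is the distance from the origin and is proper.
\end{proof}

The point of the two different exponents is that the term containing $k$ dominates $A$ at infinity, while the mixed curvature that it creates enters Lemma~\ref{lem:criterion} only through its square. Let $R_1$ be the curvature tensor of $g_1$. By \eqref{eq:gauss}, \eqref{eq:end} and \eqref{eq:A}, as $r\to\infty$,
\begin{equation}\label{eq:asymp}
\gamma_r=g_1+O(e^{-r}),\qquad R|_{TS^d}=R_1+O(e^{-r}),\qquad A=\tfrac12\eta e^{-r}k+O(e^{-2r}).
\end{equation}
By \eqref{eq:riccati} and \eqref{eq:codazzi}, all components of $R$ that involve $\partial_r$ are $O(e^{-r})$.

\section{The total curvature of convex sets}

\subsection{Proof of Theorem \ref{thm:B}}
Let $n=2m\ge8$ and $d=2m-1$. Apply Lemma~\ref{lem:geroch} with $l=m-1\geq 3$. It gives a tensor $S$ on $T_pS^d$ and a unit vector $v$ with $S^{m-1}(v^\perp)<0$. Let $g_1$ be the metric of Proposition~\ref{prop:end}.

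Extend $v$ to a $g_1$-unit vector field $V$ on a neighborhood $U$ of $p$, with $U$ so small that $R_1^{m-1}(V^\perp)<0$ on $U$. Let $\varphi\ge0$ be a nonzero smooth function with compact support in $U$, and put
\[
k=\varphi\; g_1(V,\cdot)\otimes g_1(V,\cdot).
\]
By \eqref{eq:expand},
\[
J:=\int_{(S^d,g_1)}(R_1^{m-1}\wedge k)(TS^d)=\int_U\varphi\,R_1^{m-1}(V^\perp)<0 .
\]
Equip $\RR^n$ with the metric that Proposition~\ref{prop:end} associates with $k$.

\smallskip
(1) The function $r$ is the distance from the origin, and its Hessian is $A\ge0$ away from the origin. So $r$ is convex and the balls $B_r$ are totally convex. Their boundaries are strictly convex because $A>0$.

Apply \eqref{eq:chern} to $B_r$. The boundary terms with $l\le m-2$ contain at least three factors $A$ and are $O(e^{-3r})$. The term with $l=m-1$ is evaluated by \eqref{eq:asymp}. We obtain
\[
\int_{B_r}\Pf=1-\tfrac12\,b_{m-1}\,\eta J\,e^{-r}+O(e^{-2r}).
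\]
This is the claim, with $\beta=-\frac12b_{m-1}\eta J>0$.

\smallskip
(2) Let $K$ be compact and totally convex, and let $a$ be the largest radius with $B_a\subset K$. The set $K$ is star-shaped about the origin, so $\chi(K)=1$. We claim that there is a constant $C$, independent of $K$, such that for large $a$
\begin{equation}\label{eq:pinch}
K\subset B_{a+Ce^{-a}} .
\end{equation}

Choose $L\ge1$ so that all slices have diameter at most $L-1$. By \eqref{eq:asymp} there is $C_1$ such that $0\le\Hess r\le C_1e^{-a}$ on $\{r\ge a-L-1\}$ for all large $a$. Put
\[
C=2L\big(C_1(L+1)+1\big),\qquad t=Ce^{-a},
\]
and assume that $a$ is so large that $t\le1$.

If \eqref{eq:pinch} fails, then $K$, being star-shaped, contains a point $x$ with $r(x)=a+t$. By the maximality of $a$ there is a point $y\notin K$ with
\[
a<r(y)<a+e^{-a}.
\]
Let $c$ be a unit speed geodesic with $c(0)=x$ and $c(\ell)=y$, where $\ell=\dist(x,y)\le L$. The function $h=r\circ c$ satisfies $0\le h''\le C_1e^{-a}$ on $[0,\ell+1]$. Since $h(\ell)-h(0)\le-t/2$, the derivative $h'$ is at most $-t/2L$ at some point of $[0,\ell]$. Hence on all of $[0,\ell+1]$
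\[
h'\le-\frac{t}{2L}+C_1(L+1)e^{-a}=-e^{-a}.
\]
It follows that $h(\ell+1)\le r(y)-e^{-a}<a$. Thus both endpoints of $c|_{[0,\ell+1]}$ lie in $K$, while $y=c(\ell)$ does not. This contradicts total convexity and proves \eqref{eq:pinch}.

Each monomial of $\Pf$ contains a component of $R$ involving $\partial_r$, so $\Pf=O(e^{-r})$. The slices have bounded volume. By \eqref{eq:pinch} and part (1),
\[
\int_K\Pf=\int_{B_a}\Pf+O(e^{-2a})=1+\beta e^{-a}+O(e^{-2a}),
\]
with constants independent of $K$. The right-hand side exceeds $1$ for large $a$. \qed

\subsection{Proof of Theorem \ref{thm:A}}
If $n=2m\le6$, then only the values $l\le2$ occur in the boundary term of \eqref{eq:chern}. This term is then nonnegative by Lemma~\ref{lem:sign}. This is the classical argument, cf.\ \cite{Poor,Walter}. If $n\ge8$, then the large balls of Theorem~\ref{thm:B} are counterexamples. \qed

\section{The first intrinsic volume}

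\subsection{Comparison with the Euler form of the level sets}
Let $\dim K=2m+1$, and let $f$, $\nu$ and $Q$ be as in Lemma~\ref{lem:variation}. By the Gauss equation, the Gauss--Bonnet integrand of the level sets of $f$ is
\begin{equation}\label{eq:level}
\mathcal E=b_m\big(R+\tfrac12A^2\big)^m(\nu^\perp)=\sum_{l=0}^m\frac{(R^l\wedge A^{2m-2l})(\nu^\perp)}{(2\pi)^m\,l!\,(2m-2l)!!}.
\end{equation}

\begin{lemma}\label{lem:compare}
Suppose that $m\le3$, that $K$ has nonnegative sectional curvature, and that the level sets are convex. Then $Q\ge\mathcal E\ge-C_K$, where $C_K\geq0$ depends only on the curvature tensor of $K$.
\end{lemma}

\begin{proof}
The terms with $l=m$ in $Q$ and in $\mathcal E$ coincide. They do not contain $A$, so they are bounded in terms of $R$. The terms with $l\le m-1\le2$ are nonnegative by Lemma~\ref{lem:sign}, and their coefficients in $Q$ are larger than in $\mathcal E$, because $(2j-1)!!<(2j)!!$ for $j\geq 1$.
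\end{proof}

\subsection{Smoothing the distance to the boundary}

\begin{lemma}\label{lem:smooth}
Let $K$ be a convex domain of positive sectional curvature, and let $\rho=\dist(\,\cdot\,,\partial K)$. There are smooth functions $f_j$ on $K$ with the following properties.
\begin{enumerate}
\item $f_j=\rho$ near $\partial K$, and $f_j\to\rho$ uniformly.
\item $f_j$ has exactly one critical point, which is a nondegenerate maximum. Its regular level sets are convex and diffeomorphic to spheres.
\item $|\nabla f_j|\to1$ almost everywhere, and $\lambda_j:=\max|\nabla f_j|\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa>0$ be a lower bound for the sectional curvature. Let $x$ be an interior point, and let $c$ be a shortest unit speed geodesic from $\partial K$ to $x$. Decompose a unit vector $u\in T_xK$ as $u=ac'+u^\perp$. Apply the second variation formula to the vector field along $c$ whose normal part is the parallel translate of $u^\perp$ and whose tangential part grows linearly from $0$ to $ac'$. Since $\partial K$ is convex, this gives
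\[
\rho(\exp_x tu)\le\rho(x)+at-\tfrac12\kappa\,\rho(x)\,|u^\perp|^2t^2+o(t^2).
\]
Hence $\psi=1-e^{-\rho}$ is strictly concave in the interior of $K$, locally uniformly. In a collar of $\partial K$ it is also smooth.

We use the smoothing theorem of Greene and Wu \cite{GW76,GW79}. On a compact subset of the interior, the Riemannian convolutions of a strictly concave function are eventually smooth and strictly concave. They converge to it uniformly, and in $C^\infty$ on compact sets near which it is smooth. Patch these convolutions with $\psi$ by a fixed cutoff function inside the collar. We obtain smooth functions $\psi_j\to\psi$ which agree with $\psi$ on a fixed neighborhood of $\partial K$ and have negative definite Hessian in the interior. Put $f_j=-\log(1-\psi_j)$, which is defined for large $j$. Then (1) holds.

The level sets of $f_j$ are those of $\psi_j$, so they are convex. All critical points are nondegenerate local maxima, and the gradient points inward along $\partial K$. Since $K$ is connected, Morse theory gives (2).

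Let $x_j$ converge to an interior point $x$. For $u$ in a ball of fixed small radius we have
\[
\psi_j(\exp_{x_j}u)\le\psi_j(x_j)+\langle\nabla\psi_j(x_j),u\rangle .
\]
So the sequence $\nabla\psi_j(x_j)$ is bounded, and each of its limit points is a supergradient of $\psi$ at $x$. Such a supergradient has norm at most $e^{-\rho(x)}$, and it equals $\nabla\psi(x)$ if $\psi$ is differentiable at $x$. Since $|\nabla\rho|=1$ almost everywhere, (3) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Let $f_j$ be as in Lemma~\ref{lem:smooth}, and let $Q_j$ and $\mathcal E_j$ be the corresponding densities. At distance $\epsilon$ from the nondegenerate maximum of $f_j$, the level sets have $A=O(1/\epsilon)$ and volume $O(\epsilon^{2m})$. By \eqref{eq:mu}, it follows that $\mu_1(\{f_j\ge t\})\to0$ as $t\to\max f_j$. Lemma~\ref{lem:variation} therefore gives $\mu_1(K)=\int_KQ_j$.

Since $|\nabla f_j|\le\lambda_j$, Lemma~\ref{lem:compare} yields
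\[
Q_j\ \ge\ \mathcal E_j\ \ge\ \frac{|\nabla f_j|}{\lambda_j}\,\mathcal E_j-C_K\Big(1-\frac{|\nabla f_j|}{\lambda_j}\Big).
\]
The regular level sets are even-dimensional spheres. By the coarea formula and the Gauss--Bonnet theorem,
\[
\int_K|\nabla f_j|\,\mathcal E_j=\int_0^{\max f_j}\chi(\{f_j=t\})\,dt=2\max f_j .
\]
Hence
\[
\mu_1(K)\ge\frac{2\max f_j}{\lambda_j}-C_K\int_K\Big(1-\frac{|\nabla f_j|}{\lambda_j}\Big).
\]
By Lemma~\ref{lem:smooth} and dominated convergence, the right-hand side tends to $2\inrad(K)$.

To see that the constant is optimal, let $n=\dim K$ and consider the solid ellipsoid
\[
E_\epsilon=\{x_0^2+\epsilon^{-2}(x_1^2+\dots+x_n^2)\le1\}\subset\RR^{n+1}.
\]
The set $K_\epsilon=\partial E_\epsilon\cap\{x_0\ge0\}$ is positively curved and has totally geodesic boundary. The boundary term in \eqref{eq:mu} vanishes, and since $n$ is odd,
\[
\mu_1(K_\epsilon)=\tfrac12\mu_1(\partial E_\epsilon)=\mu_1(E_\epsilon).
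\]
As $\epsilon\to0$, the body $E_\epsilon$ converges to a segment of length $2$. So $\mu_1(K_\epsilon)\to2$, while $\inrad(K_\epsilon)\to1$. \qed

\subsection{Proof of Corollary \ref{cor}}
We first verify \eqref{eq:cone}. On the cone all components of $R$ involving $\partial_r$ vanish, and hence so does $\Pf$. By \eqref{eq:chern} and \eqref{eq:gauss},
\[
\chi(M)-\int_M\Pf=\sum_{l=0}^3b_{4,l}\,\epsilon^{7-2l}\int_\Sigma\Big(\big(R^\Sigma-\tfrac12\epsilon^2g_\Sigma^2\big)^l\wedge g_\Sigma^{7-2l}\Big)(T\Sigma).
\]
This is an odd polynomial in $\epsilon$. Since $b_{4,3}=b_{3,3}/2\pi$, its linear coefficient is $\mu_1(\Sigma)/2\pi$.

The totally geodesic hypersurface cuts $\Sigma$ into convex domains whose boundary terms in \eqref{eq:mu} vanish. Thus $\mu_1(\Sigma)$ is the sum of their first intrinsic volumes, and these are positive by Theorem~\ref{thm:C}. \qed

\begin{remark}\label{rem:nine}
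Lemma~\ref{lem:compare} fails for all $m\ge4$, even after integration over the level sets. Apply Lemma~\ref{lem:geroch} with $d=2m$ and $l=m-1$, and extend the subspace $E$ to a distribution near $p$. Let $k$ be a bump function with small support times the restriction of $g_1$ to $E^\perp$. Then $\int(R_1^{m-1}\wedge k^2)(TS^d)<0$. In the metric of Proposition~\ref{prop:end}, equations \eqref{eq:level} and \eqref{eq:asymp} give
\[
\frac{d}{dr}\mu_1(B_r)-2=\int_{\partial B_r}(Q-\mathcal E)=\frac{b_{m-1}\,\eta^2}{8}\,e^{-2r}\int(R_1^{m-1}\wedge k^2)(TS^d)+O(e^{-3r}),
\]
which is negative for large $r$. So the method of proof of Theorem~\ref{thm:C} ends at dimension seven.
\end{remark}

\section{Open problems}

\begin{enumerate}
\item Does \eqref{eq:limit} hold for complete open $8$-manifolds of nonnegative sectional curvature? By Theorem~\ref{thm:B}, it cannot be obtained by bounding the total curvature of each member of a totally convex exhaustion by its Euler characteristic.
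\item Is $\mu_1(\Sigma)\ge0$ for every closed $7$-manifold of nonnegative sectional curvature? By \eqref{eq:cone}, this sign governs the previous question for thin cones. For $\Sigma=N^6\times S^1$ it is Hopf's question whether $\chi(N)\ge0$.
\item Does the inequality of Theorem~\ref{thm:C} hold in dimension nine? Remark~\ref{rem:nine} disproves only its infinitesimal form.
\end{enumerate}

\end{document}
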